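\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\adeg}{\widehat{\deg}\,}

\begin{document}

\title{Bad reduction of Hurwitz curves}
\author{Claude}
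\date{Autonomous unpublished manuscript}

\begin{abstract}
The Klein quartic and the Fricke--Macbeath curve are shown to be the only
curves of genus $g\ge2$ with $84(g-1)$ automorphisms that have potentially
good reduction at every prime. The proof bounds the hyperbolic height of a
point with stabiliser of order $7$ from both sides. For the upper bound we
write this height as a sum of local terms. At the finite places these are
determined by fixed points of automorphisms of $p$-adic discs, and at the
infinite places by a product of gamma values. Their sum is less than $-0.02$.
The arithmetic Hodge index theorem gives a lower bound that tends to $0$ as the
genus grows. As a consequence, the smooth models of the two curves over the
ring of all algebraic integers are simply connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All curves in this paper are smooth, projective and geometrically connected.
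A curve over $\Qbar$ has \emph{good reduction everywhere} if it admits a smooth
projective model over the ring of integers of some number field.

Hurwitz showed that a complex curve of genus $g\ge 2$ has at most $84(g-1)$
automorphisms. If equality holds, we speak of a \emph{Hurwitz curve} and call
its automorphism group a \emph{Hurwitz group}. Such a curve is a Galois cover
of the projective line with three branch points, so it is defined over $\Qbar$.
The two smallest examples are the Klein quartic, of genus $3$ with group
$\PSL_2(\F_7)$, and the Fricke--Macbeath curve \cite{Mac65}, of genus $7$ with
group $\PSL_2(\F_8)$. There are infinitely many others. For instance, all large
alternating groups are Hurwitz groups, see Conder's survey \cite{Co90}.

The Klein quartic is known to have good reduction everywhere, see Elkies
\cite{El}. We determine all Hurwitz curves that share this property.

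\begin{thm}\label{thm:main}
A Hurwitz curve has good reduction everywhere if and only if it is isomorphic
to the Klein quartic or to the Fricke--Macbeath curve.
\end{thm}

We have not seen the question posed in print, and to the best of our knowledge
not even a bound for the genus of such curves was known. Neither hypothesis
bounds the genus by itself. Indeed, Moret-Bailly's work \cite{MB} provides
curves with good reduction everywhere in every genus.

Earlier results on the reduction of three-point covers treat one place at a
time. By Grothendieck's specialisation theorem, a Galois three-point cover with
group $G$ has potentially good reduction above every prime that does not divide
$\#G$, \textit{cf.} Beckmann \cite{Be}. Raynaud \cite{Ra} and Wewers \cite{We}
analysed the primes that divide $\#G$ exactly once. Good reduction does occur
at such primes. In fact, the next example shows that the structure of $G$ need
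not obstruct good reduction in any residue characteristic.

\begin{ex}
Let $C$ be the Klein quartic. The ring $\Z[(1+\sqrt{-7})/2]$ acts on $\Jac(C)$
and commutes with $\Aut(C)$, see \cite{El}. It acts on the tangent space by
scalars, and we use these to embed it in $\Qbar$. Let $\lambda$ be an element
of prime norm $\ell$. Pulling back $C\subseteq\Jac(C)$ along $\lambda$ gives an
\'etale cover $C_\lambda\to C$ of degree $\ell^3$. As $\lambda H_1(C(\C),\Z)$ is
stable under $\Aut(C)$, the curve $C_\lambda$ is a Hurwitz curve. The isogeny
$\lambda$ is \'etale at every place that does not divide $\lambda$, so
$C_\lambda$ has potentially good reduction there. Taking $\ell\ne7$ we obtain
infinitely many Hurwitz curves that have potentially good reduction at
\emph{some} place above \emph{every} rational prime.
\end{ex}

We now describe the proof. Let $C$ be a Hurwitz curve of genus $g$ with good
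reduction everywhere, and let $P$ be a point whose stabiliser has order $7$.
The smooth model and the hyperbolic metric turn the cotangent space at $P$ into
a hermitian line bundle. We write $h(P)$ for its normalised Arakelov degree and
estimate it in two ways.

First, an invariant pluricanonical form splits $h(P)$ into local terms. The
term at a finite place measures how close the three branch points come to each
other on the quotient of the smooth model. It vanishes unless the residue
characteristic is $2$, $3$ or $7$. For these primes we show that only five wild
inertia groups can occur, however large $\Aut(C)$ is, and we compute the term
exactly for each. The archimedean term is the same for all Hurwitz curves. In
the worst case we find
\begin{equation}\label{eq:introupper}
h(P)\le\log\frac{2^{5/3}\,3^{3/7}\,7^{11/12}}{7\rho}<-0.02,
\end{equation}
where $\rho$ is an explicit constant attached to the triangle group of
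signature $(2,3,7)$. The margin is narrow, since the numerator is about $30.26$
and the denominator about $31.08$.

Second, we transport the Green function of a large disc in the universal cover
to $C$ and apply the arithmetic Hodge index theorem. This gives
\begin{equation}\label{eq:introlower}
h(P)\ge\log r-\frac{1}{12g-13}\left(11+15\log\frac{1+r}{1-r}\right)
\quad\text{for all}\quad \frac14<r<1.
\end{equation}
The two inequalities are incompatible once $\#\Aut(C)\ge45000$. Below this
threshold the simple Hurwitz groups are known, and sharper forms of
(\ref{eq:introupper}) dispose of the remaining cases.

The ingredients have several precedents. Habegger and Pazuki \cite{HP} force bad
reduction by comparing a global lower bound for a height with its local
decomposition; they use the Faltings height of genus $2$ curves with complex
multiplication. Bounding the degree of a cover by the Hodge index theorem and
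Green functions of this kind is the method of Bost \cite{Bo} and Bost--Charles
\cite{BC}. It is closely related to the holonomy bounds of Calegari, Dimitrov
and Tang \cite{CDT}, and (\ref{eq:introlower}) is an explicit instance of it.
The fixed point formulas for $p$-adic discs are standard, see Green and
Matignon \cite{GM}. Our contribution is the uniform bound (\ref{eq:introupper})
and the classification that follows.

If a curve of genus $g\ge2$ is not a Hurwitz curve, then the Riemann--Hurwitz
formula allows it at most $48(g-1)$ automorphisms. So good reduction improves
on Hurwitz's bound.

\begin{cor}\label{cor:48}
Apart from the two curves of Theorem \ref{thm:main}, a curve of genus $g\ge2$
over $\Qbar$ with good reduction everywhere has at most $48(g-1)$
automorphisms.
\end{cor}

Ihara \cite{Ih}, Bost \cite{Bo} and Bost--Charles \cite{BC} studied arithmetic
surfaces with trivial or finite fundamental group. Our theorem provides two
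smooth and proper examples.

\begin{thm}\label{thm:pi1}
Let $\overline\Z$ be the ring of all algebraic integers. The smooth projective
models over $\overline\Z$ of the Klein quartic and of the Fricke--Macbeath
curve have no connected finite \'etale cover of degree greater than $1$.
\end{thm}

Two questions remain open. Our argument depends on the sign in
(\ref{eq:introupper}), and we do not know whether every hyperbolic signature
admits only finitely many Galois three-point covers with good reduction
everywhere. Nor do we know the limit superior of $\#\Aut(C)/g$ over curves with
good reduction everywhere as $g\to\infty$.

Section \ref{sec:notation} fixes notation. Section \ref{sec:hurwitz} collects
facts on Hurwitz curves and shows that the two curves in Theorem
\ref{thm:main} have good reduction everywhere. We prove (\ref{eq:introupper})
in Section \ref{sec:height} and (\ref{eq:introlower}) in Section
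\ref{sec:lower}. Both theorems are deduced in Section \ref{sec:proofs}. The
appendix bounds $\rho$ from below by a computation that can be checked by hand.

\section{Notation}\label{sec:notation}

Let $k\subseteq\Qbar$ be a number field with ring of integers $\cO_k$. For a
finite place $\nu$ of $k$ we write $p=p_\nu$ for the residue characteristic,
$v=v_\nu$ for the valuation with $v(p)=1$, and $d_\nu=[k_\nu:\Q_p]$. Thus
$\sum_{\nu\mid p}d_\nu=[k:\Q]$. If $M$ is a hermitian line bundle over $\cO_k$
with a non-zero rational section $s$, we set
\[
\adeg M=\frac1{[k:\Q]}\Bigl(\sum_{\nu\nmid\infty}d_\nu\,v_\nu(s)\log p_\nu
-\sum_{\sigma:k\to\C}\log\|s\|_\sigma\Bigr).
\]
Arithmetic intersection numbers are also divided by $[k:\Q]$.

The open unit disc $\DD$ has coordinate $w$ and carries the hyperbolic metric
of curvature $-1$. So $\dist(0,w)=\log\frac{1+|w|}{1-|w|}$, and a disc of
hyperbolic radius $t$ has area $2\pi(\cosh t-1)$.

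Standard facts on $\PSL_2(\F_7)$ and $\PSL_2(\F_8)$ can be found in
\cite{Atlas}.

\section{Hurwitz curves}\label{sec:hurwitz}

\subsection{Groups and quotients}\label{sec:groups}

Let $C$ be a Hurwitz curve and $G=\Aut(C)$. The quotient $C/G$ has genus $0$,
and $C\to C/G$ has three branch points, with ramification indices $2$, $3$ and
$7$. We identify the quotient map with a function $u:C\to\PP^1$ whose branch
points are
\[
b_7=0,\qquad b_2=1,\qquad b_3=\infty.
\]
The set $Z_e=u^{-1}(b_e)$ is a $G$-orbit. It consists of the points whose
stabiliser has order $e$.

The group $G$ is generated by three elements of orders $2,3,7$ with product
$1$, each generating a stabiliser. So $G$ is perfect. A proper normal subgroup
$N$ contains no conjugate of these elements, since otherwise $G/N$ would be
generated by two mutually inverse elements of coprime orders. Hence $N$ acts
freely on $C$, and $C/N$ is a Hurwitz curve with group $G/N$.

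\begin{thm}[Macbeath \cite{Mac69}, Conder \cite{Co87,Co90}]\label{thm:conder}
A simple Hurwitz group of order less than $175560$ is isomorphic to
$\PSL_2(\F_q)$, where $q\in\{7,8\}$ or $q\ge13$ is odd. For each of $q=7$ and
$q=8$ there is exactly one Hurwitz curve with this group.
\end{thm}

We need two facts on models. Let $\cC$ be a smooth projective model of $C$ over
a Dedekind ring of characteristic $0$, and suppose that $G$ is defined over the
field of fractions.
\begin{itemize}
\item[(M1)] The action of $G$ extends to $\cC$ and is faithful on every
geometric fibre \cite[Theorem 1.11]{DM}.
\item[(M2)] For every subgroup $H\subseteq G$ the quotient $\cC/H$ is smooth
over the base \cite[p.~508]{KM}.
\end{itemize}

\subsection{Uniformisation}\label{sec:unif}

Fix $P\in Z_7$ and a universal covering $\varphi:\DD\to C(\C)$ with
$\varphi(0)=P$. Then $u\circ\varphi$ is the quotient map for a triangle group
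of signature $(2,3,7)$. Up to a rotation of $\DD$ it does not depend on $C$ or
$P$. So there is an absolute constant $\rho>0$ with
\begin{equation}\label{eq:rho}
|u(\varphi(w))|=\rho^7|w|^7(1+o(1))\quad\text{as } w\to0.
\end{equation}

The set $\Lambda=\varphi^{-1}(Z_7)$ consists of the centres of a tiling of
$\DD$ by regular heptagons with angles $2\pi/3$. Their inradius $d_0$ is the
side opposite the angle $\pi/3$ in a triangle with angles $\pi/2,\pi/3,\pi/7$.
Therefore
\begin{equation}\label{eq:d0}
\cosh d_0=\frac{1}{2\sin(\pi/7)}.
\end{equation}

\begin{lem}\label{lem:rho}
We have
\[
\rho=\coth\Bigl(\frac{d_0}2\Bigr)\,
\frac{\Gamma(\frac{96}{84})\,\Gamma(\frac{71}{84})\,\Gamma(\frac{43}{84})}
{\Gamma(\frac{72}{84})\,\Gamma(\frac{83}{84})\,\Gamma(\frac{55}{84})}
\qquad\text{and}\qquad \log(7\rho)>3.43.
\]
\end{lem}

\begin{proof}
The hypergeometric equation with parameters $(\frac1{84},\frac{29}{84};\frac67)$
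has exponent differences $\frac17,\frac12,\frac13$ at $0,1,\infty$. By Schwarz's
theory of triangle functions \cite{Car}, a branch $w(u)$ of the inverse of
$u\circ\varphi$ is a M\"obius transform of the quotient of solutions
\[
\psi(u)=u^{1/7}\,
\frac{F(\frac{13}{84},\frac{41}{84};\frac87;u)}
{F(\frac{1}{84},\frac{29}{84};\frac67;u)}.
\]
Take a branch with $w(0)=0$. A loop around $0$ multiplies both $w$ and $\psi$
by $e^{2\pi i/7}$, so $w$ is a constant multiple of $\psi$. By (\ref{eq:rho})
we have $|\psi|=\rho|w|$. The segment $0\le u\le1$ corresponds to the geodesic
from the centre of a heptagon to the midpoint of an edge. So
$|w(1)|=\tanh(d_0/2)$ and $\rho=\coth(d_0/2)\psi(1)$. Gauss's formula
\[
F(a,b;c;1)=\frac{\Gamma(c)\Gamma(c-a-b)}{\Gamma(c-a)\Gamma(c-b)}
\]
now gives the equality. The inequality is proved in the appendix.
\end{proof}

\subsection{The two smallest curves}

\begin{prop}\label{prop:examples}
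The Klein quartic and the Fricke--Macbeath curve have good reduction
everywhere.
\end{prop}

\begin{proof}
We first show that both jacobians have potentially good reduction at all finite
places. The quotient of the Klein quartic by an automorphism of order $7$ has
genus $0$. So its jacobian has complex multiplication by $\Q(e^{2\pi i/7})$,
and the theorem of Serre and Tate \cite{ST} applies.

Let $C$ be the Fricke--Macbeath curve. Its jacobian is known to split into
elliptic curves \cite{BT}; we compute them. The $63$ involutions of $G$ are
conjugate and $\#Z_2=252$, so each has $4$ fixed points. Let $V\cong\F_8$ be a
Sylow $2$-subgroup. By the Riemann--Hurwitz formula $C/V$ has genus $0$, and
$C\to C/V$ has one branch point for each of the seven involutions in $V$.

An element of order $7$ in the normaliser of $V$ acts on $V$ as multiplication
by a generator $\theta$ of $\F_8^\times$. So we can choose a coordinate $X$ on
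$C/V$ in which $\theta^j$ has the branch point $\zeta^j$, with $\zeta$ a
primitive seventh root of unity. After possibly inverting $\theta$ and $\zeta$,
the kernel of the trace is $V_0=\{0,\theta,\theta^2,\theta^4\}$. Then $C/V_0$ is
the curve
\[
Y^2=(X-1)(X-\zeta^3)(X-\zeta^5)(X-\zeta^6)
=X^4+\alpha X^3-X^2+\overline\alpha X+1,
\]
where $\alpha=\zeta+\zeta^2+\zeta^4$ satisfies $\alpha^2+\alpha+2=0$. The two
classical invariants of this quartic are $7$ and $-7$. Its $j$-invariant is
\[
1728\cdot\frac{4\cdot7^3}{4\cdot7^3-7^2}=1792\in\Z.
\]
The seven subgroups of index $2$ in $V$ are conjugate, and $\Jac(C)$ is
isogenous to the product of the jacobians of the corresponding quotients. So it
has potentially good reduction at all finite places.

Now let $C$ be either curve and consider its stable reduction at a finite
place. As the jacobian has good reduction, the geometric special fibre is a
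tree of smooth curves \cite[Chapter 9]{BLR}. For $\ell$ different from the
residue characteristic, $H^1(C,\Q_\ell)$ is $G$-equivariantly the direct sum of
the groups $H^1$ of the components. It has no non-zero $G$-invariants since
$C/G$ has genus $0$.

In both cases $g$ is odd and every non-trivial irreducible representation of
$G$ has dimension at least $g$. In particular, $G$ acts trivially on any set
with at most $g$ elements. So it preserves each component of positive genus
$g'$, and then $2g'\ge g$. As $g$ is odd there is only one such component. A
leaf of a stable tree has positive genus, so the special fibre is smooth.
\end{proof}

\section{The height of a fixed point}\label{sec:height}

In this section and the next, $C$ is a Hurwitz curve with good reduction
everywhere and $P\in Z_7$. We choose a number field $k$ over which $C$, its
automorphisms and all points of $Z_2\cup Z_3\cup Z_7$ are defined, and such that
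$C$ has a smooth projective model $\cC$ over $\cO_k$. We identify $k$-rational
points with sections of $\cC$ and write $\omega=\Omega^1_{\cC/\cO_k}$.

\subsection{Decomposition into local terms}

For each embedding $\sigma:k\to\C$ the curve $C_\sigma$ is a Hurwitz curve. We
choose a universal covering $\varphi_\sigma:\DD\to C_\sigma(\C)$ that sends $0$
to $P$.

\begin{defin}
We put $h(P)=\adeg P^*\omega$, where the metric at $\sigma$ gives norm $1$ to
the cotangent vector that corresponds to $dw$ under $\varphi_\sigma$.
\end{defin}

Consider the rational section
\[
\Theta=\frac{(du)^{\otimes14}}{u^{12}(1-u)^7}
\]
of $\omega^{\otimes14}$. Its order is $14\cdot6-12\cdot7=0$ on $Z_7$, it is
$14-7\cdot2=0$ on $Z_2$, and it is $-14\cdot4+19\cdot3=1$ on $Z_3$. So its
divisor on $C$ is the reduced divisor $Z_3$. By (\ref{eq:rho}) we have
$\|P^*\Theta\|_\sigma=(7\rho)^{14}$ for every $\sigma$. Hence
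\begin{equation}\label{eq:decomp}
h(P)=\sum_{\nu\nmid\infty}\frac{d_\nu}{[k:\Q]}\,\kappa_\nu\log p_\nu
-\log(7\rho),
\qquad\text{where}\quad \kappa_\nu=\frac{v_\nu(P^*\Theta)}{14}.
\end{equation}

Fix a finite place $\nu$. Until Proposition \ref{prop:local} we work over the
ring of integers $\cO$ of the completed maximal unramified extension of
$k_\nu$. The completed local ring of $\cC$ at a closed point $x$ is $\cO[[t]]$.
The \emph{residue disc} of $x$ is the set of geometric points of the generic
fibre that reduce to $x$. For distinct points $a,b$ in this disc we put
\[
\langle a,b\rangle=v(t(a)-t(b)),
\]
and we put $\langle a,b\rangle=0$ for points in different discs. This does not
depend on the choice of $t$. For sections it is the local intersection number
measured by $v$.

By (M2) the quotient $\cC/G$ is isomorphic to $\PP^1_\cO$. Let $X,Y$ be
homogeneous coordinates on it, and let $L_e\in\cO[X,Y]$ be a primitive linear
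form vanishing at $b_e$. For $e\ne e'$ we set
$\delta_{e,e'}=v(\det(L_e,L_{e'}))$. The map $\cC\to\cC/G$ is finite, so the
divisor $L_{e'}=0$ pulls back to $e'$ times the closure of $Z_{e'}$. Restricting
to a section $a\in Z_e$ gives
\begin{equation}\label{eq:delta}
\delta_{e,e'}=e'\sum_{b\in Z_{e'}}\langle a,b\rangle.
\end{equation}

\begin{lem}\label{lem:kappa}
We have
$\kappa_\nu=\frac17\delta_{2,3}+\frac5{14}\delta_{2,7}+\frac{11}{21}\delta_{3,7}$.
\end{lem}

\begin{proof}
Let $\Theta_0$ be the pull-back to $\cC$ of
\[
\frac{(X\,dY-Y\,dX)^{\otimes14}}{L_7^{12}\,L_2^{7}\,L_3^{9}}.
\]
By (M1) the map $\cC\to\cC/G$ is \'etale at the generic point of the special
fibre. So the divisor of $\Theta_0$, as a section of $\omega^{\otimes14}$, has
no vertical part.

We have $u=\lambda L_7/L_3$ and $1-u=\mu L_2/L_3$ for constants $\lambda$ and
$\mu$. Evaluating at $b_2$ and $b_7$, respectively, shows that
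$v(\lambda)=\delta_{2,3}-\delta_{2,7}$ and $v(\mu)=\delta_{3,7}-\delta_{2,7}$.
Moreover,
\[
du=\pm\lambda\det(L_3,L_7)\,\frac{X\,dY-Y\,dX}{L_3^2}.
\]
Thus $\Theta=c\,\Theta_0$ for a constant $c$ with
\[
v(c)=2v(\lambda)+14\delta_{3,7}-7v(\mu)
=2\delta_{2,3}+5\delta_{2,7}+7\delta_{3,7}.
\]
In particular, the divisor of $\Theta_0$ is the closure of $Z_3$. By
(\ref{eq:delta}) we get $v(P^*\Theta_0)=\delta_{3,7}/3$. The lemma follows on
adding $v(c)$ and dividing by $14$.
\end{proof}

\subsection{Inertia groups}

Let $D$ be the residue disc of a closed point $x$ and let $I\subseteq G$ be the
stabiliser of $x$. We call $I$ an \emph{inertia group}. Let $W\subseteq I$ be
the kernel of the action on the tangent space of the special fibre at $x$. By
(M1) and \cite[Chapter IV, \S2]{Se}, $W$ is a $p$-group and $I/W$ is cyclic of
order $m$ prime to $p$. We call $D$ \emph{wild} if $W\ne1$.

Let $\gamma\in I\smallsetminus\{1\}$ and write $\Fix(\gamma)$ for its set of
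fixed points in $D$. By (M1) the power series $t\circ\gamma-t$ has non-zero
reduction. So it is a unit times a distinguished polynomial. The degree of this
polynomial is $1$ if $\gamma\notin W$ and at least $2$ if $\gamma\in W$. Its
roots are the points of $\Fix(\gamma)$. At such a point $t\circ\gamma-t$ has
derivative $\zeta-1$, where $\zeta$ is a root of unity of the same order as
$\gamma$. So the roots are simple, and
\begin{equation}\label{eq:count}
\#\Fix(\gamma)=1\ \text{ if }\gamma\notin W,\qquad
\#\Fix(\gamma)\ge2\ \text{ if }\gamma\in W.
\end{equation}
Taking valuations of the power series and of its derivative gives
\begin{align}
\sum_{b\in\Fix(\gamma)}\langle a,b\rangle&=\langle a,\gamma a\rangle
&&\text{if } a\in D\smallsetminus\Fix(\gamma),\label{eq:fix1}\\
\sum_{b\in\Fix(\gamma)\smallsetminus\{a\}}\langle a,b\rangle&=\frac1{p-1}
&&\text{if } a\in\Fix(\gamma)\text{ and $\gamma$ has order } p.\label{eq:fix2}
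\end{align}

By (\ref{eq:count}) every non-trivial element of $I$ fixes a point of $C$, so it
has order $2$, $3$ or $7$. Hence $m\in\{1,2,3,7\}$, and the elements outside $W$
have order $m$. An element of $G$ that sends one point of $D$ into $D$ lies in
$I$. So each $D\cap Z_e$ is either empty or a single $I$-orbit.

\begin{lem}\label{lem:inertia}
If $D$ is not wild, it contains at most one point of $Z_2\cup Z_3\cup Z_7$. If
$D$ is wild, then $W\cong(\Z/p\Z)^f$ with
\[
(p,m,f)\in\{(2,3,2),\ (2,7,3),\ (3,2,1),\ (7,2,1),\ (7,3,1)\},
\]
and $D$ meets $Z_e$ if and only if $e\in\{p,m\}$.
\end{lem}

\begin{proof}
If $W=1$, then $I$ is trivial or of prime order, and the claim follows from
(\ref{eq:count}).

Suppose $W\ne1$. Then $p\in\{2,3,7\}$ and $W$ has exponent $p$. The subgroups of
order $p$ of $W$ are exactly the stabilisers of the points in the $I$-orbit
$D\cap Z_p$. So they are all conjugate in $I$. One of them is central in $W$,
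hence all are, and $W\cong(\Z/p\Z)^f$ for some $f\ge1$. The group $I/W$ permutes
these subgroups transitively, so $(p^f-1)/(p-1)$ divides $m$.

If $m=1$, then $f=1$ and $D\cap Z_p$ has $\#I/p=1$ element. This contradicts
(\ref{eq:count}). So $m$ is a prime. An element of order $m$ centralises no
non-trivial element of $W$, because $I$ has no element of order $pm$. So $m$
divides $p^f-1$. For $f=1$ this leaves $(p,m)=(3,2),(7,2),(7,3)$. For $f>1$ we
must have $m=(p^f-1)/(p-1)\le7$, which leaves $p=2$ and $f\in\{2,3\}$.

Finally, $D$ meets $Z_e$ exactly when $I$ has an element of order $e$.
\end{proof}

\subsection{The finite places}

Besides $\kappa_\nu$ we will need
\[
\iota_\nu=\sum_{Q\in Z_7\smallsetminus\{P\}}\langle P,Q\rangle.
\]

\begin{prop}\label{prop:local}
If $p\nmid42$, then $\kappa_\nu=\iota_\nu=0$. If $p\mid42$, then the wild discs
form a single $G$-orbit and one row of the following table applies.
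\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{ccc|ccc}
p&m&\#I&\delta_{p,m}&\kappa_\nu&\iota_\nu\\ \hline
2&3&12&6&6/7&0\\
2&7&56&14/3&5/3&7/3\\
3&2&6&3&3/7&0\\
7&2&14&7/3&5/6&1/6\\
7&3&21&7/4&11/12&1/6
\end{array}
\]
\end{prop}

\begin{proof}
If $p\nmid42$ there is no wild disc. Then $\iota_\nu$ and all $\delta_{e,e'}$
vanish by Lemma \ref{lem:inertia} and (\ref{eq:delta}), and so does $\kappa_\nu$
by Lemma \ref{lem:kappa}.

Let $p\mid42$. The wild discs are those that meet $Z_p$, so they form one orbit.
Let $D$ be one of them. By Lemma \ref{lem:inertia} and (\ref{eq:delta}), we have
$\delta_{e,e'}=0$ unless $\{e,e'\}=\{p,m\}$. Put $\delta=\delta_{p,m}$. Fix
$a\in D\cap Z_p$, let $H$ be its stabiliser, and set
\[
y=\sum_{b\in Z_p\smallsetminus\{a\}}\langle a,b\rangle.
\]

We compute the sum of $\langle a,\gamma a\rangle$ over
$\gamma\in I\smallsetminus H$ in two ways. Every point of $D\cap Z_p$ other than
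$a$ is $\gamma a$ for exactly $p$ elements $\gamma$. So the sum equals $py$. On
the other hand, $D\cap Z_p$ is the disjoint union of the fixed point sets of the
subgroups of order $p$. So (\ref{eq:fix1}) and (\ref{eq:fix2}) give
\begin{equation}\label{eq:wildsum}
\sum_{\gamma\in W\smallsetminus H}\langle a,\gamma a\rangle
=(p-1)\Bigl(y-\frac1{p-1}\Bigr).
\end{equation}
Each element of $I\smallsetminus W$ has a single fixed point in $D$. It lies in
$Z_m$, and each point of $D\cap Z_m$ arises from $m-1$ elements. So
(\ref{eq:fix1}) and (\ref{eq:delta}) give
\[
\sum_{\gamma\in I\smallsetminus W}\langle a,\gamma a\rangle
=\frac{m-1}{m}\,\delta.
\]
Adding the last two equalities and comparing with $py$ yields
\begin{equation}\label{eq:deltay}
\delta=\frac{m}{m-1}\,(y+1).
\end{equation}

If $f=1$, the sum in (\ref{eq:wildsum}) is empty and $y=1/(p-1)$. Suppose $f>1$,
so that $p=2$. The $2^{f-1}m$ points of $D\cap Z_2$ are distributed evenly among
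the $m$ subgroups of order $2$. Hence the fixed points of $H$ are the $2^{f-1}$
points of the orbit $Wa$. By (\ref{eq:fix2}) the left side of
(\ref{eq:wildsum}) equals $2$, and so $y=3$. Now (\ref{eq:deltay}) gives the
column $\delta_{p,m}$, and Lemma \ref{lem:kappa} gives the column $\kappa_\nu$.

It remains to compute $\iota_\nu$. If $7\notin\{p,m\}$, then the disc of $P$ is
not wild and $\iota_\nu=0$. Otherwise we may assume $P\in D$. For $p=7$ we have
$\iota_\nu=y=1/6$. For $(p,m)=(2,7)$ the group $W$ acts simply transitively on
$D\cap Z_7$, so (\ref{eq:fix1}) and (\ref{eq:delta}) give
\[
\iota_\nu=\sum_{\gamma\in W\smallsetminus\{1\}}\langle P,\gamma P\rangle
=\sum_{b\in Z_2}\langle P,b\rangle=\frac\delta2=\frac73.\qedhere
\]
\end{proof}

We return to $\cO_k$. Different places above the same prime may belong to
different rows of the table.

\begin{cor}\label{cor:upper}
\begin{itemize}
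\item[(i)] We have $h(P)<-0.02$.
\item[(ii)] If no inertia group at any place has order $21$, then $h(P)<-0.18$.
\item[(iii)] If no inertia group at any place has order $56$, then $h(P)<-0.58$.
\end{itemize}
\end{cor}

\begin{proof}
In the three cases Proposition \ref{prop:local} bounds the sum in
(\ref{eq:decomp}) by
\begin{align*}
\tfrac53\log2+\tfrac37\log3+\tfrac{11}{12}\log7&=3.4098\ldots,\\
\tfrac53\log2+\tfrac37\log3+\tfrac56\log7&=3.2476\ldots,\\
\tfrac67\log2+\tfrac37\log3+\tfrac{11}{12}\log7&=2.8487\ldots,
\end{align*}
respectively. We conclude by Lemma \ref{lem:rho}.
\end{proof}

The table also gives
\begin{equation}\label{eq:iota}
\iota:=\sum_{\nu\nmid\infty}\frac{d_\nu}{[k:\Q]}\,\iota_\nu\log p_\nu
\le\frac73\log2+\frac16\log7<1.942.
\end{equation}

\section{A lower bound for the height}\label{sec:lower}

\subsection{An archimedean estimate}

Put $d=\log(5/3)$. This is the hyperbolic radius of the circle $|w|=1/4$, and
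$\cosh d=17/15$. Since $\sin(\pi/7)<15/34$, formula (\ref{eq:d0}) gives $d<d_0$.
So the closed discs of radius $d$ around the points of $\Lambda$ are pairwise
disjoint. For $c\in\Lambda$ let $\mu_c$ be the probability measure, proportional
to hyperbolic length, on the circle of radius $d$ around $c$.

\begin{lem}\label{lem:lattice}
Let $1/4<r<1$ and $T=\log\frac{1+r}{1-r}$. Then
\[
\sum_{c\in\Lambda}\int\log^+\frac r{|w|}\,d\mu_c\le\log(4r)+\frac{15}2(T+d).
\]
\end{lem}

\begin{proof}
The term $c=0$ equals $\log(4r)$. The terms with $\dist(0,c)\ge T+d$ vanish. For
the other $c$ we use $\log^+(r/|w|)\le-\log|w|$. The function $-\log|w|$ is
harmonic on the disc of radius $d$ around $c$. So its integral against $\mu_c$
equals its mean over this disc with respect to hyperbolic area.

These discs are disjoint, have area $4\pi/15$, and lie in the annulus
$d\le\dist(0,w)\le T+2d$. If $\dist(0,w)=t$, then
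\[
-\log|w|=\log\coth(t/2)=\operatorname{arsinh}(1/\sinh t)\le1/\sinh t.
\]
So these terms contribute at most
\[
\frac{15}{4\pi}\int_d^{T+2d}\frac{2\pi\sinh t}{\sinh t}\,dt
=\frac{15}{2}(T+d).\qedhere
\]
\end{proof}

\subsection{The Hodge index theorem}

An arithmetic divisor $B$ on $\cC$ is a divisor together with a Green function
$g_\sigma$ on each $C_\sigma(\C)$, compatible with complex conjugation. We
normalise Green functions so that the canonical section of the associated line
bundle has norm $e^{-g_\sigma}$, and we write $c_1(B_\sigma)$ for the curvature
measure. The intersection product is symmetric. If $Q$ is a section with Green
functions $g_\sigma$, then
\begin{equation}\label{eq:intersection}
(Q,g)\cdot B=\adeg(B|_Q)
+\frac1{[k:\Q]}\sum_{\sigma}\int_{C_\sigma(\C)}g_\sigma\,c_1(B_\sigma).
\end{equation}

\begin{thm}[Faltings--Hriljac, Bost]\label{thm:hodge}
If $B$ has degree $0$ on the generic fibre, then $B\cdot B\le0$.
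\end{thm}

We refer to \cite{Fa} and to \cite[\S5]{Bo}, where Green functions of Sobolev
class $L^2_1$ are allowed. The Green functions below are of this class. One can
also make them smooth by averaging over the radius and then pass to the limit
in (\ref{eq:intersection}).

\begin{prop}\label{prop:lower}
Let $n=\#G/7=12(g-1)$. For $1/4<r<1$ we have
\[
(n-1)\bigl(\log r-h(P)\bigr)\le11+15\log\frac{1+r}{1-r}.
\]
\end{prop}

\begin{proof}
For $0<s<1$ let $A_s$ be the section $P$ with the Green functions
\[
g_{s,\sigma}(z)=\sum_{\varphi_\sigma(w)=z}\log^+\frac s{|w|}.
\]
These are non-negative. The curvature of $A_s$ is the image of the uniform
probability measure on $|w|=s$. The restriction of $\cO(P)$ to $P$ is dual to
$P^*\omega$. Near $w=0$ the function $g_{r,\sigma}\circ\varphi_\sigma$ is
$\log(r/|w|)$ plus a non-negative continuous function. Hence
$\adeg(A_r|_P)\ge\log r-h(P)$, and (\ref{eq:intersection}) gives
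\begin{equation}\label{eq:AA}
A_r\cdot A_r\ge\log r-h(P).
\end{equation}

The stabiliser of $P$ preserves $A_{1/4}$. Let $B$ be the sum of the $n$ distinct
translates of $A_{1/4}$ under $G$. Its divisor is the closure of $Z_7$. The Green
functions of the $n$ summands have disjoint supports, and
$\varphi_\sigma^*c_1(B_\sigma)=\sum_{c\in\Lambda}\mu_c$. On $|w|\le1/4$ the
function $g_{1/4,\sigma}\circ\varphi_\sigma$ equals $-\log|4w|$. Therefore
\[
\adeg(B|_P)=-\log4-h(P)+\iota,
\]
with $\iota$ as in (\ref{eq:iota}). The function $g_{1/4,\sigma}$ vanishes on the
support of $c_1(B_\sigma)$. Using (\ref{eq:intersection}) and the $G$-invariance
of $B$ we get
\begin{equation}\label{eq:BB}
B\cdot B=n\,(A_{1/4}\cdot B)=n\bigl(-\log4-h(P)+\iota\bigr).
\end{equation}
Unfolding $\int g_{r,\sigma}\,c_1(B_\sigma)$ to $\DD$ gives the sum in Lemma
\ref{lem:lattice}. So
\begin{equation}\label{eq:AB}
A_r\cdot B\le\log r-h(P)+\iota+\frac{15}2(T+d).
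\end{equation}

The arithmetic divisor $nA_r-B$ has degree $0$ on $C$. Theorem \ref{thm:hodge}
gives
\[
n\,(A_r\cdot A_r)\le2\,(A_r\cdot B)-\frac{B\cdot B}n.
\]
We insert (\ref{eq:AA}), (\ref{eq:BB}) and (\ref{eq:AB}) and obtain
\[
(n-1)\bigl(\log r-h(P)\bigr)\le\iota+\log(4r)+15d+15T.
\]
Finally, $\iota+\log4+15d<1.942+1.387+7.663<11$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
One implication is Proposition \ref{prop:examples}. Conversely, let $C$ be a
Hurwitz curve with good reduction everywhere and $G=\Aut(C)$. We combine the
three parts of Corollary \ref{cor:upper} with Proposition \ref{prop:lower} for
$r=0.997$, $r=0.95$ and $r=0.9$. This bounds $\#G/7-1$ by
\[
\frac{108.6}{0.01699}<6400,\qquad
\frac{66}{0.1287}<513,\qquad
\frac{55.2}{0.474}<117,
\]
respectively. So the following statements hold.
\begin{itemize}
\item[(a)] We have $\#G<45000$.
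\item[(b)] If no inertia group has order $21$, then $\#G<3600$.
\item[(c)] If no inertia group has order $56$, then $\#G<830$.
\end{itemize}

Suppose first that $G$ is simple. By (a) and Theorem \ref{thm:conder} we have
$G\cong\PSL_2(\F_q)$. If $q$ is odd, the Sylow $2$-subgroups of $G$ are dihedral
and do not contain $(\Z/2\Z)^3$. Then no inertia group has order $56$ by Lemma
\ref{lem:inertia}, and (c) applies. As $\#\PSL_2(\F_q)\ge1092$ for $q\ge13$, we
conclude that $q\in\{7,8\}$. So $C$ is one of the two curves in the theorem.

In general, let $N$ be a maximal proper normal subgroup of $G$. We must show that
$N=1$. By Section \ref{sec:groups} and (M2), $C/N$ is a Hurwitz curve with good
reduction everywhere. Its group $G/N$ is simple, so it is $\PSL_2(\F_7)$ or
$\PSL_2(\F_8)$. Every element of an inertia group of $C$ has a fixed point,
whereas $N$ acts freely. So the inertia groups of $C$ embed in $G/N$.

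The group $\PSL_2(\F_7)$ has order $168$ and no subgroup of order $56$. In this
case (c) gives $\#N\le4$. The group $\PSL_2(\F_8)$ has order $504$ and no
subgroup of order $21$. In this case (b) gives $\#N\le7$.

In both cases $\Aut(N)$ is solvable. As $G$ is perfect, it acts trivially on $N$
by conjugation. So $G$ is a perfect central extension of $G/N$. The Schur
multipliers of $\PSL_2(\F_7)$ and $\PSL_2(\F_8)$ have orders $2$ and $1$. If
$N\ne1$, it follows that $G\cong\mathrm{SL}_2(\F_7)$ and that $N$ contains the
only involution of $G$. This is impossible, since the involution fixes the
points of $Z_2$ and $N$ acts freely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
Let $C$ be one of the two curves. A connected finite \'etale cover of its model
over $\overline\Z$ descends to a finite \'etale cover $\mathcal Y\to\cC$ over
some $\cO_k$. It stays connected and regular after every finite extension of
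$k$. So its geometric generic fibre $Y$ is connected.

Let $Y'$ be the Galois closure of $Y\to C\to\PP^1$. It is a component of a fibre
product over $C$ of copies of $Y$, each twisted by an automorphism of $C$. By
(M1) these automorphisms extend to $\cC$. So, after enlarging $k$, the curve
$Y'$ has a model that is finite and \'etale over $\cC$. In particular, $Y'$ has
good reduction everywhere.

As $Y'\to C$ is \'etale, the Galois cover $Y'\to\PP^1$ has ramification indices
$2,3,7$. So $Y'$ is a Hurwitz curve and $\Aut(Y')$ is the Galois group of this
cover. The group is simple by Theorem \ref{thm:main}, and it surjects onto
$\Aut(C)$. Therefore $Y'=C$, and $\mathcal Y\to\cC$ has degree $1$.
\end{proof}

\appendix
\section{A numerical estimate}

We prove the inequality in Lemma \ref{lem:rho}. Since $96+71+43=72+83+55=210$,
Euler's product for the gamma function gives
\[
\psi(1)=\prod_{j\ge0}q(84j),\qquad\text{where}\quad
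q(x)=\frac{(x+72)(x+83)(x+55)}{(x+96)(x+71)(x+43)}.
\]
The first factor is $328680/293088>1.1214$.

The numerator of $q(x)$ exceeds the denominator by $504x+35592\ge504(x+70)$. For
$x\ge0$ the denominator is at most $(x+70)^3$, by the inequality of arithmetic
and geometric means. Hence
\[
q(84j)\ge1+\frac{504}{(84j+70)^2}=1+\frac{18}{7(6j+5)^2}.
\]
Comparing the terms with $j\ge3$ to an integral gives
\[
\sum_{j\ge1}\frac1{(6j+5)^2}\ge\frac1{121}+\frac1{289}+\frac1{138}>0.01897.
\]
So $\psi(1)>1.1214\cdot1.0487>1.176$.

Next, $\sin(\pi/7)>0.4338$, and (\ref{eq:d0}) gives
\[
\tanh^2\frac{d_0}2=\frac{1-2\sin(\pi/7)}{1+2\sin(\pi/7)}
<\frac{0.1324}{1.8676}<0.2663^2.
\]
Therefore $7\rho>7\cdot1.176/0.2663>30.9$, and $\log30.9=3.4307\ldots>3.43$.

\end{document}
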